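\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\title[Projective Structures on Connected Sums]{Real Projective Structures on Connected Sums of Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm_intro}{Theorem}
\newtheorem{cor_intro}[thm_intro]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{defi}[prop]{Definition}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Sph}{\mathbb{S}^3}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\begin{abstract}
We prove that every closed orientable three-manifold is a connected summand of a closed three-manifold carrying a real projective structure. In particular, closed projective three-manifolds need not be prime. The structures are assembled from branched covers of the sphere, Hopf manifolds and circle bundles over surfaces.
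\end{abstract}

\maketitle

\section*{Introduction}

O.~Guichard and A.~Wienhard \cite{GW} identified the Hitchin component for $\mathrm{PSL}_4(\RR)$ with a moduli space of real projective structures on the unit tangent bundle of a surface, and asked how these structures can be glued from simpler pieces. Here we use gluing to study the more basic question of which closed three-manifolds carry a real projective structure at all. We prove the following.

\begin{thm_intro}\label{thm:main}
For every closed connected orientable three-manifold $M_0$ there is a closed orientable three-manifold $N$ such that $M_0\#N$ admits a real projective structure. The structure can be chosen so that its holonomy is trivial on $\pi_1(M_0)$.
\end{thm_intro}

A real projective structure is an atlas with values in $\PP^3(\RR)$ whose coordinate changes are locally projective. Thurston's eight geometries all have projective models, up to a subgroup of index two for the product geometries \cite{Mo}. Convex projective structures on manifolds with a nontrivial torus decomposition were constructed by Y.~Benoist \cite{Be} and by S.~Ballas, J.~Danciger and G.-S.~Lee \cite{BDL}. In the other direction, D.~Cooper and W.~Goldman \cite{CG} proved that $\PP^3(\RR)\#\PP^3(\RR)$ has no projective structure. Thus $N$ cannot be omitted from Theorem~\ref{thm:main}.

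To our knowledge, all closed orientable examples known so far were prime, and it was an open question whether any nontrivial connected sum is projective. The usual connected sum construction of conformal geometry is not available, since no projective map exchanges the two sides of a round sphere. Applying Theorem~\ref{thm:main} to a connected sum, we obtain

\begin{cor_intro}
There are closed real projective three-manifolds which are not prime. Any finite list of closed orientable prime three-manifolds occurs among the prime summands of one of them.
\end{cor_intro}

Our structures have holonomy in $\SL_4(\RR)$. The cone over such a structure, divided by a homothety, is an affine structure on the product with a circle. Hence

\begin{cor_intro}
For $M_0$ and $N$ as in Theorem~\ref{thm:main}, the closed four-manifold $(M_0\#N)\times S^1$ admits an affine structure.
\end{cor_intro}

Let us outline the proof. The complement of a ball in $M_0$ embeds in a branched cover of the sphere, away from the ramification. We make the branch locus a polygon and prolong its edges to closed projective lines. Ramification along a closed line can be removed: one replaces a tube around it by a covering of a piece of the ``diagonal'' projective circle bundle of \cite{GW}.

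The difficulty is that the prolonged edges puncture the part of $M_0$ that we want to keep. We repair each puncture with a disc, which we call a \emph{cap}. The cap passes through two affine Hopf manifolds $(\RR^3-\{0\})/\langle g\rangle$. In each of them the ramification is confined to the upper half-space, although every singular line is a complete line. The lower half-space is then free, and the disc closes up there.

Several ideas come from earlier work. Such free half-spaces are the crescents of S.~Choi's decomposition theory \cite{Ch}, where they appear as the obstruction to $2$-convexity. Regluing along slits is classical for branched complex projective structures on surfaces, see for example \cite{GKM}. Gluing along tubes around lines was used by Ma.~Kato \cite{Kato} for complex threefolds. The form of Theorem~\ref{thm:main} is that of M.~Kapovich's theorem on conformally flat four-manifolds \cite{Ka}.

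Some questions remain. We have no useful control of $N$, and we do not know whether the connected sum of two copies of $S^2\times S^1$ is projective. Our construction uses complete projective lines in an essential way, so it leaves open whether a nontrivial connected sum of three-manifolds can be affine.

\smallskip
{\bf Structure of the paper:} Section~\ref{sec:conv} fixes the terminology. In Section~\ref{sec:branched} we remove ramification along closed lines. Section~\ref{sec:reglue} describes the regluing procedure, and Section~\ref{sec:caps} constructs the caps. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. The Appendix contains two topological facts about branched covers and links.

\section{Conventions}\label{sec:conv}

\begin{quote}
We fix the model geometry and introduce the surfaces along which we will cut.
\end{quote}

\subsection{The Projective Sphere}
Let $\Sph$ be the sphere of rays in $\RR^4$. All projective structures below are modeled on $(\SL_4(\RR),\Sph)$. They are oriented, and they induce structures modeled on $\PP^3(\RR)$.

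\emph{Lines} and \emph{planes} are great circles and great spheres. An affine chart is an open hemisphere. A \emph{convex set} is a compact convex subset of an affine chart.

\subsection{Strips}
Two lines in a plane meet in two points $\pm o$ and divide the plane into four lunes. A \emph{strip} is the union of two opposite closed lunes. The two lines are its \emph{edges}, the points $\pm o$ are its \emph{vertices}, and the two open lunes form its \emph{interior}. A \emph{cut} is a segment which lies in one of the lunes, joins the two edges and avoids the vertices.

\begin{fact}\label{fact:band}
Let $m$ be a line in a plane, let $k$ be a convex set in that plane disjoint from $m$, and let $o\in m$. There is a strip which contains $k$ in its interior and meets $m$ only at its vertices $\pm o$.
\end{fact}

Indeed, when $m$ is the line at infinity, one takes a band between two parallel lines of direction $o$, together with its antipodal image.

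\section{Branched Projective Structures}\label{sec:branched}

\begin{quote}
We show that ramification along closed lines can be removed without changing a given compact set.
\end{quote}

Let $Z$ be a compact space with a projective structure on the complement of a closed set $\Sing(Z)$. Suppose that near each point of $\Sing(Z)$ it is isomorphic to the double cover of a round ball in $\Sph$, branched along one diameter or along two diameters. In the second case we call the center a \emph{crossing}.

Going straight on at the crossings, we write $\Sing(Z)$ as a finite union of closed curves, the \emph{singular lines}. The local projection to $\Sph$ can be continued along a singular line. We say that the line \emph{closes up} if this continuation returns to the projection we started from.

\begin{defi}
The space $Z$ is a \emph{branched projective space} if all singular lines close up, and the two diameters at each crossing belong to different singular lines.
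\end{defi}

\begin{prop}\label{prop:unbranch}
Let $Z$ be a branched projective space. Every compact subset of $Z-\Sing(Z)$ has a neighborhood which embeds projectively in a closed, possibly disconnected, projective three-manifold.
\end{prop}

\subsection{Filling Tori}
Identify $\RR^4$ with $\CC^2$, and let $h:\Sph\to\PP^1(\CC)$ be the Hopf fibration. For a round disc $D\subset\PP^1(\CC)$, the set $h^{-1}(D)$ is a tube around a line. Every line is a fiber for a suitable identification.

\begin{lem}\label{lem:fill}
Let $T$ be a finite connected cover of the torus $h^{-1}(\partial D)$. There is a compact projective manifold $E$ whose boundary consists of a positive number of copies of $T$, and which develops into the tube $h^{-1}(D)$ near each of them.
\end{lem}

\begin{proof}
Let $\Sigma$ be a closed hyperbolic surface, and lift its holonomy to $\SL_2(\RR)\subset\SL_2(\CC)$. The quotient of $h^{-1}(\mathbb{H}^2)$ by this group is a projective circle bundle over $\Sigma$, as in the diagonal example of \cite{GW}. Remove the part lying over a small open round disc $D'$. An element of $\SL_2(\CC)$ maps $D'$ to the complement of $D$. We obtain a projective manifold $E_0\simeq\Sigma_0\times S^1$, where $\Sigma_0=\Sigma-D'$, which proves the lemma for the trivial cover.

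Let $f$ be the class of the fiber and $d$ the class of $\partial\Sigma_0$. Then $\pi_1(T)$ has a basis of the form $mf$, $kd+jf$, with $m,k\geq1$. Take an unbranched cover of $\Sigma$ of degree $2m$. Over it take a cyclic cover of degree $k$, branched at the centers of the $2m$ lifts of $D'$, with local monodromy $1$ at half of them and $-1$ at the others. This gives a cover $\Sigma_1\to\Sigma_0$ with $2m$ boundary components, each of degree $k$.

Since $2mj=0$ in $\ZZ/m\ZZ$, there is a homomorphism $\pi_1(\Sigma_1\times S^1)\to\ZZ/m\ZZ$ sending $f$ to $1$ and each boundary curve of $\Sigma_1$ to $-j$. The corresponding cover is the required manifold $E$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:unbranch}}
We first remove the crossings. The deck transformations of the local models define an involution of a neighborhood of $\Sing(Z)$. The quotient is a projective manifold $V$, in which the singular lines are closed geodesics.

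Since such a geodesic closes up, we can move it to a nearby closed geodesic by moving the line onto which it develops. After a generic small move the geodesics are pairwise disjoint. The old and the new geodesics cobound singular annuli in an arbitrarily small neighborhood of the old ones. Hence there is a double cover of $V$, branched along the new geodesics, which agrees with the given one outside this neighborhood. We use it to replace the given one.

Now remove thin disjoint tubes around the singular lines. Each boundary component is a finite cover of a torus $h^{-1}(\partial D)$, and the remaining manifold develops to the outside of $h^{-1}(D)$ near it. So we can glue in the manifolds $E$ of Lemma~\ref{lem:fill}. To match the numbers of boundary components, we start with a sufficiently divisible number of copies of $Z$. All changes take place arbitrarily close to $\Sing(Z)$. \qed

\section{Regluing along Strips}\label{sec:reglue}

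\begin{quote}
We build branched projective spaces by cutting along strips and regluing crosswise. A strip is allowed to pass through another strip into a different sheet.
\end{quote}

\subsection{Systems of Ribbons}
We start from a compact space $X$, whose components are called \emph{sheets}. Each sheet is either a closed projective manifold or a cover of $\Sph$ simply branched along a polygonal link. Near a ramification point above a vertex of the link, $X$ is the double cover of a ball branched along two radii. We call this point a \emph{corner}. The radii opposite to these two span the \emph{outer sector} of the corner, which has two lifts to $X$.

A \emph{closed ribbon} is a strip in $\Sph$. An \emph{open ribbon} is one lune of a strip, or both lunes joined at only one vertex. An open ribbon has two \emph{ends}, which are vertices.

A \emph{track} of a ribbon is a subdivision of it by finitely many disjoint cuts, together with a projective immersion of a neighborhood of each piece into the unramified part of $X$. The ends of an open ribbon are excepted and are treated in (S1) below. The images of the pieces are called \emph{slits}.

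\begin{defi}
A \emph{system} is a finite family of ribbons, each with two tracks, satisfying the following conditions.
\begin{enumerate}
\item[(S1)] Near an end of an open ribbon, the two tracks are the two lifts of the outer sector of a corner. Every corner occurs once in this way.
\item[(S2)] Let $\kappa$ be a cut of a track, and let $\varphi,\varphi'$ be the maps of the two adjacent pieces. There are a ribbon $H$ of the family, called the \emph{host}, and a projective map $a$ of $\Sph$ such that, near $\kappa$,
\[
\varphi=\psi\circ a,\qquad \varphi'=\psi'\circ a,
\]
where $\psi,\psi'$ are maps of the two tracks of $H$. The segment $a(\kappa)$, called a \emph{junction}, lies in the interior of $H$ and avoids the cuts of both its tracks. The image under $a$ of the given ribbon is transverse to $H$.
\item[(S3)] The junctions on a ribbon are pairwise disjoint. The slits are embedded and pairwise disjoint, except for the incidences in \textup{(S1)} and \textup{(S2)}.
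\end{enumerate}
\end{defi}

In words, (S2) says that a slit may end on another slit, provided it is continued from the corresponding place in the other track of the host.

Given a system, cut $X$ open along all slits. For each ribbon, glue each side of the first track to the opposite side of the second track. Call the result $Z$.

\begin{lem}\label{lem:reglue}
The space $Z$ is locally modeled as in Section~\ref{sec:branched}. Its singular set consists of the ramification set of $X$ and the edges of the ribbons, and its crossings are the vertices of the ribbons. Along an edge of a ribbon, the local projection to $\Sph$ is the inverse of the maps of the tracks. In particular, the edges of closed ribbons close up.
\end{lem}

\begin{proof}
Consider a point of a ribbon which is not an end and lies on no cut or junction. The two tracks embed a small ball around it in two places. Regluing produces the double cover of this ball branched along the edges that it meets. This is a pair of balls at an interior point, and one of the two singular models otherwise.

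Near a corner, $X$ consists of two balls glued crosswise along the sector between the two radii. By (S1) we also glue them crosswise along the opposite sector, and we obtain a crossing.

Near a point of a cut, we reglue the host first. This produces two projective balls. By (S2), the maps $\varphi$ and $\varphi'$ combine into a single embedding into one of them. After doing this for both tracks if necessary, we are back in the first case. This also describes $Z$ near the junctions.
\end{proof}

We will use the following consequence of the definition of $Z$. A surface in $X$ which reaches a slit at interior points, and is continued from the other track on the other side, defines a continuous map into $Z$.

\subsection{Doors and Corridors}
A \emph{door} is a closed ribbon whose two tracks have no cuts. Doors serve only as hosts. We will place the first track of a door in a sheet where some slits have to end. The next lemma provides the second track and continues those slits.

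\begin{lem}\label{lem:corridor}
Let $K$ be a convex set with two supporting planes $\Pi_0,\Pi_3$, such that the line $m=\Pi_0\cap\Pi_3$ misses $K$. For $i=0,3$, let $D_i\subset\Pi_i$ be a strip containing $K\cap\Pi_i$ in its interior, with $m\not\subset D_i$. Let $\Pi_1,\Pi_2$ be planes through $m$ which divide $K$ into three consecutive slices.

Then for $i=1,2$ there are strips $D_i\subset\Pi_i$, containing $K\cap\Pi_i$ in their interiors, such that $D_i\cap D_{i+1}=\emptyset$ for $i=0,1,2$.
\end{lem}

\begin{proof}
Choose $o_1\in m-D_0$ and $o_2\in m-D_3$ with $o_2\neq\pm o_1$. Apply Fact~\ref{fact:band} with these vertices. Strips in two different planes of the pencil can only meet on $m$.
\end{proof}

Suppose that $K$ contains disjoint pieces of ribbons, each running from $\Pi_0$ to $\Pi_3$. Take three new sheets $\Sph$. For $i=0,1,2$, put into the sheet number $i$ a track of $D_i$, a track of $D_{i+1}$, and the parts of the pieces lying between these two strips. Conditions (S2) and (S3) hold in these sheets. We call this a \emph{corridor along $K$} from $D_0$ to $D_3$.

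We always choose $\Pi_1,\Pi_2$ to avoid the vertices of the ribbons. The condition $m\not\subset D_i$ is obtained by moving $D_i$ slightly. This is harmless, since all requirements that we make on doors are open.

Any part of a single ribbon between two disjoint cuts can be carried by corridors, whatever doors are given at the two cuts. To see this, subdivide it into pieces whose convex hulls are quadrilaterals with the cuts as opposite sides, and put a door across each new cut.

\subsection{Exits}
In suitable linear coordinates $(x,n,u,w)$, any strip has the form
\begin{equation}\label{eq:strip}
\{n=0,\ |x|\leq|u|\}.
\end{equation}
We set $t=w/u$. In the affine chart $u=1$, with coordinates $(x,n,t)$, one of the lunes is $[-1,1]\times\{0\}\times\RR$.

\begin{lem}\label{lem:exit}
Let $D$ be the strip \eqref{eq:strip}. Let $K_1,\dots,K_r$ be convex sets, each meeting the plane $n=0$ in a nonempty subset of the interior of $D$. Suppose that $t$ maps these subsets to pairwise disjoint intervals.

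If $\delta>0$ is small and $\delta_1,\dots,\delta_r\in[-\delta,\delta]$ are distinct and nonzero, there are strips $D_j$ in the planes $n=\delta_ju$ with the following properties. They are disjoint from each other and from $D$. The strip $D_j$ contains the section of $K_j$ in its interior, and misses $K_i\cap\{|n|\leq\delta|u|\}$ for $i\neq j$.
\end{lem}

\begin{proof}
Strips are invariant under the antipodal map, so we may work in the chart $u=1$. For small $\delta$, the sets $K_j\cap\{|n|\leq\delta|u|\}$ are bounded and still have disjoint ranges of $t$. Take for $D_j$ a band in the plane $n=\delta_j$ whose direction is close to that of the $x$-axis, with different directions for different $j$. All the planes meet along the line $n=u=0$. The strips $D,D_1,\dots,D_r$ meet this line only at their vertices, which are distinct.
\end{proof}

\section{Caps}\label{sec:caps}

\begin{quote}
We construct a part of a system in which a loop around a bundle of three ribbons becomes contractible in the complement of the singular set.
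\end{quote}

\subsection{A Configuration in a Hopf Manifold}\label{sec:hopf}
Let $(x,y,z,w)$ be coordinates on $\RR^4$, and write $(x,y,z)$ for points of the affine chart $w=1$. Set
\[
u=z-w,\qquad n=y-z+2w,\qquad t=w/u,
\]
and let $\cA$ be the strip \eqref{eq:strip}. Its vertices are $\pm v$, where $v=(0,-1,1)$. We call $n>0$ its \emph{front} side. In the chart $u=1$, let $P$ be the prism $\Delta\times\RR$, where $\Delta$ is the triangle in the $(x,n)$-plane with vertices $(\pm1,0)$ and $(0,-4)$. The front face of $P$ is a lune of $\cA$.

For a large number $\lambda$ set
\[
g(x,y,z)=(\lambda x,\lambda y,10z),\qquad \Pi=g\{n=0\}=\{y/\lambda=z/10-2\}.
\]
Let $F$ be the line through $f=(0,2,4)\in\cA$ with direction $(5,2,1)$. It contains the point $b'=(5,4,5)$. Let $B$ be the line through $v$ and $b=g^{-1}b'$. In the chart $w=1$ we consider the following compact sets:
\begin{itemize}
\item the parts $A_0$ of $\cA$ and $P_0$ of $P$ between $v$ and $\Pi$;
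\item the segment $B_0$ of $B$ from $b$ through $v$ to $\Pi$;
\item the segment $F_0$ of $F$ from $f$ to $\Pi$.
\end{itemize}
Put $G_0=A_0\cup B_0\cup F_0$.

\begin{lem}\label{lem:config}
For $\lambda$ large enough the following hold.
\begin{enumerate}
\item[(a)] The segment $B_0$ meets the plane $n=0$ only at $v$, and its part with $z>1$ lies in the interior of $P$. The segment $F_0$ lies in $n>0$ except for $f$, and misses $B_0$.
\item[(b)] The sets $P_0$, $B_0$, $F_0$ reach $\Pi$ transversally, in the interior of $gA_0$ and from its front side. There $t\circ g^{-1}$ is close to $1$, and it is smaller at the end of $F_0$ than anywhere on $P_0\cap\Pi$.
\item[(c)] For $k\geq1$, the set $g^kG_0$ meets $P_0\cup G_0$ only at $b'$ and at the points described in \textup{(b)}.
\item[(d)] The sets $g^kG_0$ with $k<0$ lie in a bounded part of $\{z<3\}$. The segment $F_0$ and the sets $g^kG_0$ with $k>0$ lie in $\{z>3\}$.
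\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda\to\infty$. The line $B$ tends to $\{x=0,\ y=1-2z\}$, on which $n=-3u$. On $F$ we have $n=z-4$. This gives (a).

On compact sets, both $\Pi$ and $gA_0$ tend to the plane $z=20$. So $P_0\cup G_0$ stays bounded, with $z$ between $1/2$ and $20+o(1)$. This gives (d). On $\Pi$ we have $t\circ g^{-1}=1/(1+y/\lambda)$. On $P_0\cap\Pi$ we have $y\leq18+o(1)$, and at the end of $F_0$ we have $y=34+o(1)$. This gives (b).

The segment $gB_0$ starts at $b'$ and passes through $gv=(0,-\lambda,10)$. On compact sets it tends to the ray $\{(5,y,5)\mid y\leq4\}$. This ray misses $P_0\cup B_0$, on which $|x|\leq4$ when $z=5$. The lines $gB$ and $F$ meet only at $b'$ in the chart. Finally, $gF_0$ and the sets $g^kG_0$ with $k\geq2$ lie in $z\geq40$. This gives (c).
\end{proof}

We fix such a $\lambda$. We also fix a slightly larger prism $P^+=\Delta^+\times\RR$, containing $P$ in its interior, for which (b) and (c) still hold.

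Let $F_s$ be the parallel to $F$ through the point $f+s(0,1,1)$ of $\cA$, where $s>0$ is small. The vectors $(0,1,1)$ and $(5,2,1)$ form a basis together with $(0,1,0)$, and also together with $(1,0,0)$. The first fact shows that, for $\lambda$ large, the distance from $F_s$ to $gB$ is comparable to $s$. The second shows that $t\circ g^{-1}$ takes different values at $F_s\cap\Pi$ and $F\cap\Pi$, because its level lines on $\Pi$ have direction $(1,0,0)$.

Let $\tau$ be the reflection $(x,n,u,w)\mapsto(x,n,u,-w)$. It exchanges $v$ and $-v$, sends $t$ to $-t$, and preserves $\cA$, $P$, $P^+$ and $B$. It fixes the point $o$ at infinity in the direction $-(5,2,1)$. So both $F$ and $\tau F$ issue from $o$. They reach $\cA$ from behind, at the points $x=0$, $t=\pm1/3$.

\subsection{Putting the Configuration in Place}\label{sec:place}
A cap is attached to the following data:
\begin{itemize}
\item a point $c\in\Sph$, and a ribbon $\cR$ which starts at $c$ with a planar sector $\sigma$;
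\item two rays $d_1,d_2$ from $c$, on opposite sides of the plane of $\sigma$.
\end{itemize}
We assume that some linear form $\phi$ on $T_c\Sph$ is positive on $d_1$, $d_2$ and $\sigma-\{0\}$.

Choose vectors representing $d_1,d_2$ so that $d_1+d_2$ lies in the plane of $\sigma$. Let $e\neq0$ be a vector of that plane with $\phi(e)=0$. The directions of $\sigma$ are of the form $d_1+d_2+re$ with $r$ bounded.

Identify $T_o\Sph$ with $\RR^4/\RR o$, and write $\hat f=(0,2,4,1)$ and $\hat e=(1,0,0,0)$. We choose the coordinates of Section~\ref{sec:hopf} so that $o=c$ and
\[
d_1=\hat f,\qquad d_2=\varepsilon\,\tau\hat f,\qquad e=\varepsilon^2\hat e \qquad\text{in }\RR^4/\RR o,
\]
with $\varepsilon>0$ small. Then $d_1$ runs along $F$ and $d_2$ along $\tau F$. In the chart $w=1$ the ribbon $\cR$ is a band parallel to $F$, spread in the direction $(1,0,0)$. It lies within distance $O(\varepsilon^2)$ of $F_s$, where $s$ is comparable to $\varepsilon$. For small $\varepsilon$ it therefore misses $F$ and $gB$, and it has the properties of $F$ in Lemma~\ref{lem:config}, apart from containing $b'$.

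We still have the freedom to move the configuration by a projective map which fixes $c$ and acts trivially on $T_c\Sph$. This slides $b'$ and $\tau b'$ along their rays.

Next we choose, in this order, the following objects.
\begin{enumerate}
\item Thin strips $\cD_1,\cD_2$ with vertices $\pm c$, around the lines of $d_1,d_2$. Their planes are chosen transverse to $gB$ and to $\tau gB$ respectively.
\item A closed convex cone $K$ with vertex $c$, slightly larger than the convex hull of $\sigma$ and the lunes of $\cD_1,\cD_2$ containing $d_1,d_2$. We truncate it at the plane $n=0$. Its base $k$ lies in the interior of $\cA$, close to the segment $\{x=0,\ |t|\leq1/3\}$, and $\phi$ is still positive on its directions.
\item A much thinner strip $\cB$ around $B$, with vertices on $w=0$, in the plane spanned by $B$ and $\hat e$.
\end{enumerate}
The plane of $\cB$ meets $\cA$ only at $\pm v$. We translate $\cB$ very slightly off this plane. The new plane meets $\cA$ in two small cuts near $\pm v$, which lie in the interior of $\cB$ and divide $\cA$ into two halves. Everything that follows is stable under sufficiently small displacements of $\cD_1$ and $\cD_2$.

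\subsection{The Tracks}\label{sec:tracks}
The first tracks of $\cA,\cB,\cD_1,\cD_2$ are uncut. They are the inclusions of these strips in four separate copies $S_{\cA},S_{\cB},S_1,S_2$ of $\Sph$. We now describe the second tracks of $\cA$ and $\cB$, parts of the second tracks of $\cD_1$ and $\cD_2$, and part of one track of $\cR$.

Let $Y$ be the Hopf manifold $(\RR^3-\{0\})/\langle g\rangle$ of the chart $w=1$. We map into $Y$:
\begin{itemize}
\item the piece of $\cA$ between its cut near $v$ and $\Pi$;
\item the piece of $\cB$ between $g^{-1}\cD_1$ and $\Pi$, passing near $v$;
\item the pieces of $\cD_1$ and of $\cR$ between $\cA$ and $\Pi$.
\end{itemize}
Let $Y'$ be the Hopf manifold defined by $\tau g\tau$ in the opposite chart. We map into it the corresponding pieces of $\cA$, $\cB$ and $\cD_2$. No piece of $\cR$ lies in $Y'$.

By Lemma~\ref{lem:config} and the choices above, these slits meet only where one of them ends transversally in the interior of a slit. The lower end of $\cA$ lies on $\cB$, the lower end of $\cB$ lies on $\cD_1$ or $\cD_2$, and all other ends lie on $\cA$. Condition (S2) now prescribes the sheet in which each piece continues.

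\smallskip
\emph{The sheet $S_{\cB}$.} Both lower ends of $\cA$ continue here. We join them by the remaining half of $\cA$, which meets $\cB$ only along its two cuts.

\smallskip
\emph{The sheet $S_{\cA}$.} All continuations lie behind $\cA$. Near $\cA$ they are contained in
\[
K,\quad g^{-1}P^+,\quad g^{-1}\cD_1,\quad g^{-1}\cR,\quad \tau g^{-1}\tau P^+,\quad \tau g^{-1}\tau\cD_2,
\]
of which we keep short convex portions. Their ranges of $t$ on $\cA$ are pairwise disjoint. Indeed, the first is close to $[-1/3,1/3]$, the next three are close to $1$, and the last two are close to $-1$. Those close to $\pm1$ were separated in Lemma~\ref{lem:config}(b) and in the discussion of $F_s$. Lemma~\ref{lem:exit} gives six doors, and we continue the tracks up to them.

The door across $K$ is the \emph{entrance} of the cap. The doors across $\cR$, $\cD_1$, $\cD_2$ are its \emph{exits}. On each of these three ribbons, the entrance and the exit lie in the first lune after $c$, in this order. We join the two remaining doors by a corridor along the part of $P^+$ between them. It carries both $\cA$ and $\cB$, and completes the second track of $\cA$.

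\smallskip
\emph{The sheets $S_1$ and $S_2$.} The two lower ends of $\cB$ continue here. We lead them to doors given by Lemma~\ref{lem:exit}, and join these doors by corridors along the rest of $\cB$. This completes the second track of $\cB$.

\smallskip
Conditions (S2) and (S3) hold for everything placed so far. Only the entrance and the three exits still lack a second track.

\begin{prop}\label{prop:cap}
Suppose that these tracks are part of a system with no further slits in $Y$, $Y'$, $S_{\cA}$ or the corridor along $P^+$. Then the boundary of the section of $K$ by the entrance is contractible in $Z-\Sing(Z)$, by a homotopy which stays in these sheets.
\end{prop}

\begin{proof}
Push the loop along the lateral boundary of $K$ in $S_{\cA}$. It becomes the loop $\partial k$ on the back side of the first track of $\cA$. In $Z$, this is the loop $\partial k$ on the front side of the second track.

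The surface
\[
\bigl(\partial P\cap\{|t|\leq1/2\}\bigr)-\operatorname{int}k
\]
is a pair of pants. Its boundary consists of $\partial k$ and the two triangles $t=\pm1/2$. Push it slightly out of $P$, keeping $\partial k$ fixed. It stays in $P^+$ and avoids the edges of $\cA$. It avoids $\cB$, which lies inside $P$ for $|t|\leq1/2$. It also avoids $\cR$, $\cD_1$ and $\cD_2$, which leave $P$ transversally through the interior of $k$.

We map this surface to $Z$ by following the second track of $\cA$ through $Y$, $S_{\cA}$, the corridor, $S_{\cA}$ again and $Y'$. It passes from one sheet to the next through the interiors of the hosts. By Lemma~\ref{lem:config}(c), (d) and the choice of the doors, it meets no other slit. So it avoids $\Sing(Z)$.

It remains to contract the two triangles. The one with $t=1/2$ lies in $Y$. It lifts to a loop in the plane $z=3$ of $\RR^3-\{0\}$. By Lemma~\ref{lem:config}(d), all lifted slits in this plane lie inside the loop, and the lifted slits below it lie in a bounded part of $\{z>0\}$. Expand the loop in the plane $z=3$ to a large circle, lower this circle to the plane $z=-1$, and contract it there. This homotopy meets neither a slit nor the origin. The same argument in $Y'$ contracts the other triangle.
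\end{proof}

\section{From Branched Covers to Projective Structures}\label{sec:proof}

\begin{quote}
We prolong the edges of a polygonal branch locus to closed lines, attach two caps at each corner, and prove Theorem~\ref{thm:main}.
\end{quote}

Let $W$ be the complement of an open ball in $M_0$. By Lemma~\ref{lem:cover}, $W$ embeds in a closed connected manifold $M_1$ with a simple branched covering $p:M_1\to\Sph$, and it misses the ramification set $\widetilde Q$. If $\widetilde Q$ is empty, then $M_0$ is the sphere and there is nothing to prove.

By Lemma~\ref{lem:polygon}, we may assume that the branch locus $Q$ is a polygon in an affine chart, with the following properties. Each component has an even number of edges, no four vertices are coplanar, and every vertex is an extreme point of the convex hull $C$ of $Q$. The preimage of the open ball $\Sph-C$ is a disjoint union of copies $O_1,\dots,O_l$ of it.

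\subsection{The Complementary Polygon}
For a component of $Q$ with successive vertices $c_1,\dots,c_{2r}$, put $c_i^*=(-1)^ic_i$, and join $c_i^*$ to $c_{i+1}^*$ by the shorter arc. By general position these polygons form an embedded link $Q^*$. Its edges lie on the same lines as those of $Q$. Let $p^*:M^*\to\Sph$ be the double cover branched along $Q^*$.

Let $c$ be a vertex of $Q$, and let $\sigma$ be its outer sector. Prolong $\sigma$ to an open ribbon $\cR$ ending at $c^*$. It has one lune if $c^*=-c$, and two lunes if $c^*=c$. In both cases it ends with the outer sector of $Q^*$ at $c^*$. We use $M_1$ and $M^*$ as sheets, and let the two tracks of $\cR$ begin and end as required by (S1).

\subsection{The Tracks at a Corner}
Choose affine coordinates $(\xi_1,\xi_2,\xi_3)$ centered at $c$, with $\xi_1<0$ on $C-\{c\}$ and $\sigma\subset\{\xi_3=0\}$. Set
\[
d_1=(0,1,1),\qquad d_2=(0,1,-1),\qquad \phi_\pm=\xi_1\pm\delta\xi_2 .
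\]
For small $\delta>0$, the form $\phi_\pm$ is negative on $C-\{c\}$ and positive on $\pm d_1$, $\pm d_2$ and $\sigma-\{c\}$. The two lifts of $\sigma$ lie in two different components of $p^{-1}(\Sph-C)$, which we denote by $O_+$ and $O_-$.

We construct two caps, one for $(\sigma,d_1,d_2)$ and one for $(\sigma,-d_1,-d_2)$. Each serves one track of $\cR$. Let $K_+$ and $K_-$ be their cones. The two caps share the strips $\cD_1,\cD_2$ and the sheets $S_1,S_2$, and all their other sheets are distinct.

Each $S_i$ then has two junctions, one from each cap, on opposite rays from $c$. Using the freedom noted in Section~\ref{sec:place}, we arrange that they are not antipodal. So Lemma~\ref{lem:exit} applies to both at once.

\smallskip
\emph{Doors in $M_1$.} In $O_\pm$ we place a thin door in the plane $\phi_\pm=\eta$, with $\eta>0$ small, containing the section of $K_\pm$ in its interior. As $\eta\to0$, we can make it converge to any given line through $c$ in the plane $\phi_\pm=0$. For generic choices, the lines belonging to different vertices of $Q$ are disjoint. Hence for small $\eta$ the doors are pairwise disjoint, and they miss the small pyramids $K_\pm\cap\{\phi_\pm\leq\eta\}$ at the other corners. We join each door to the entrance of its cap by a corridor along $K_\pm$.

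\smallskip
\emph{The strips $\cD_i$.} Choose two different directions $e_1,e_2$ in the interior of $\sigma$. For very small $\rho>0$, translate $\cD_i$ so that its vertex moves from $c$ to $\rho e_i-\rho^2d_i$. It now crosses $\sigma$ along a cut of length $O(\rho^2)$ near $\rho e_i$. These two cuts are disjoint and lie in the interior of $\sigma$. They will be junctions on the host $\cR$.

From its cut, the second track of $\cD_i$ runs in the direction $d_i$ in $O_+$, and in the direction $-d_i$ in $O_-$. In each of these it stays inside $K_\pm$, and $\cD_1$ and $\cD_2$ lie on opposite sides of $\sigma$. The three ribbons pass together through the door and the corridor, and then through the cap. We join the two exits of $\cD_i$, one from each cap, by corridors along the rest of $\cD_i$. This completes its second track.

\smallskip
\emph{Doors in $M^*$.} Take a generic plane which meets $C$ only at $c$. It meets transversally each edge of $Q^*$ not adjacent to $c^*$, and no two of these intersection points are collinear with $c$. Let $\ell$ be a line through $c$ in this plane which avoids them. Displace the plane slightly so that it cuts $\cR$ just before its end. In the displaced plane, take a thin strip close to $\ell$ containing this cut in its interior.

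This strip misses $Q^*$. Its linking number with $Q^*$ changes parity when $\ell$ is rotated past one of the intersection points. We choose $\ell$ so that the linking number is even. Then the strip has two disjoint lifts to $M^*$, which are the doors for the two tracks of $\cR$. For generic choices of the lines $\ell$, the doors belonging to different corners are disjoint, and each misses the slits at the other corners.

Finally, we join the exit of each track of $\cR$ to its door in $M^*$ by corridors along $\cR$.

\subsection{Proof of Theorem~\ref{thm:main}}
Carry out this construction at every vertex of $Q$. Every track is now complete, and every door has two tracks, so we have a system. Let $Z$ be the reglued space.

By Lemma~\ref{lem:reglue}, a singular line of $Z$ is of one of two kinds. It may be an edge of a closed ribbon. Otherwise it consists of an edge of $Q$, the corresponding edge of $Q^*$, and two edges of open ribbons joining them. Along a line of the second kind, the local projection is given by $p$, by $p^*$ and by the inverses of the tracks, and these agree at the corners. So all singular lines close up. The two lines at any crossing are different. Hence $Z$ is a branched projective space.

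For each $j$, intersect a large cube with the half-spaces $\phi_\pm\leq\eta$ given by the doors in $O_j$. This is a convex polytope containing $C$ in its interior. Its exterior in $O_j$ is an open ball $O_j'$, whose closure contains the doors in $O_j$. Let $\mathcal N$ be a thin open tubular neighborhood of $\widetilde Q$, and put
\[
\widehat U=M_1-\bigl(\mathcal N\cup O_1'\cup\dots\cup O_l'\bigr).
\]
The balls $O_j'$ can be moved by an isotopy of $M_1-\mathcal N$ into a collar of $\partial\mathcal N$ which misses $W$. So $\widehat U$ contains a copy of $W$.

Let $U$ be obtained from $\widehat U$ by drilling out the pyramids $K_\pm\cap\{\phi_\pm\leq\eta\}$ in $O_\pm$, two at each corner. The interior of $U$ meets no slit, so $U$ embeds in $Z-\Sing(Z)$. Each pyramid joins $\mathcal N$ to one of the balls $O_j'$. Therefore $\widehat U$ is obtained from $U$ by attaching $2$-handles along the disjoint curves $\gamma_1,\dots,\gamma_q\subset\partial U$ which bound the bases of the pyramids.

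Each $\gamma_i$ lies in a door. We can push it through the corridor, along the lateral boundary of $K_\pm$, to the entrance of a cap. By Proposition~\ref{prop:cap}, it is contractible in the complement of $\operatorname{int}U\cup\Sing(Z)$.

Apply Proposition~\ref{prop:unbranch} to the union of $U$ and these homotopies. We obtain a closed connected oriented projective manifold $M$ containing $U$, such that every $\gamma_i$ is contractible in $M-\operatorname{int}U$. By Dehn's lemma \cite{Pa}, each $\gamma_i$ bounds a properly embedded disc in $M-\operatorname{int}U$. The usual surgery along innermost circles makes these discs disjoint. The union of $U$ with regular neighborhoods of the discs is homeomorphic to $\widehat U$.

Thus $W$ embeds in $M$, which means that $M=M_0\#N$ for a closed orientable manifold $N$. The projective structure on $U$ is induced by $p$, so its holonomy is trivial. The group $\pi_1(U)$ surjects onto $\pi_1(\widehat U)$, so the holonomy is trivial on $\pi_1(W)=\pi_1(M_0)$. \qed

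\appendix
\section{Two Topological Facts}

A branched covering of three-manifolds is \emph{simple} if its branch locus is a link, and each point of this link has exactly one ramified preimage, of index two.

\begin{lem}\label{lem:cover}
Let $W$ be a compact connected orientable three-manifold with nonempty boundary. There is a simple branched covering $M_1\to S^3$, with $M_1$ closed and connected, such that $W$ embeds in the complement of the ramification set.
\end{lem}

\begin{proof}
Let $W'$ be $W$ with a collar attached. By Whitehead's theorem \cite{Wh}, every open orientable three-manifold has a piecewise linear immersion in $\RR^3$. So there is an immersion $W'\to S^3$, which we make simplicial.

Add disjoint copies of tetrahedra of $S^3$ until each tetrahedron has the same number of preimages. Over each triangle, the two adjacent tetrahedra then have equally many free faces, and we glue these in pairs. We obtain a covering of the complement of a thin regular neighborhood of the $1$-skeleton. This neighborhood consists of balls around the vertices and tubes around the edges. We extend the covering over them, one component at a time.

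Over a tube $D^2\times I$, a component of degree $k$ of the covering of $\partial D^2\times I$ extends with $k-1$ simple branch arcs. Over the boundary of each ball, every component is then a simple branched covering of $S^2$. By the classical theorem of L\"uroth and Clebsch (see \cite{BE}), its monodromy can be written as a sequence of consecutive pairs of equal transpositions. So it extends over the ball, with boundary-parallel branch arcs joining the two points of each pair.

By general position, we can make the branch sets of different components disjoint. Components of degree one are extended without ramification. These include all components around interior simplices of $W'$. Hence $W$ embeds away from the ramification, and we keep the component of the cover which contains it.
\end{proof}

\begin{lem}\label{lem:polygon}
Every nonempty link in $\Sph$ is isotopic to a polygon in an affine chart such that each component has an even number of edges, no four vertices are coplanar, and every vertex is an extreme point of the convex hull.
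\end{lem}

\begin{proof}
Every link has an arc presentation \cite{Cr}: it lies in finitely many pages of the open book of $\Sph$ around a line, and meets each of these pages in a single arc. Replace each arc by two segments meeting on the axis dual to the binding. Then slide the vertices along the two axes into short intervals, preserving their cyclic orders.

We obtain a polygon whose vertices lie alternately on two skew segments. In affine coordinates these vertices have the form $(a,0,0)$ and $(0,b,1)$. Move them to $(a,0,\varepsilon a^2)$ and $(0,b,1-\varepsilon b^2)$, with $\varepsilon>0$ small. They are now extreme points of their convex hull. A further small perturbation puts them in general position.
\end{proof}

\end{document}
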